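\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\bS{\mathbb S}
\newcommand\bT{\mathbf T}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\ML{\mathcal{ML}}
\newcommand\Sk{\operatorname{Sk}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}

\title[Hyperbolic volume from skein algebras]{Hyperbolic volume from the skein algebras of punctured surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of the volume conjecture for the Kauffman bracket skein algebra of a punctured surface of any genus. Consider two multicurves approximating the bending laminations of a quasi-Fuchsian manifold close to the Fuchsian locus. We show that the constant term of their product in the bracelets basis, evaluated at $A=e^{i\pi/r}$, grows exponentially at a rate given by the volume of the convex core. The laminations may be irrational, and the multicurves may be uncoloured simple closed curves. The proof combines strong positivity of the bracelets basis with a zero-free region for quantum traces which is uniform over all multicurves.
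\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The structure constants of the bracelets basis of a skein algebra are now known to be positive. In this paper, we use this fact to show that they contain three-dimensional hyperbolic geometry. The results are stated in Section \ref{s:results} and the proof is outlined in Section \ref{s:outline}. Section \ref{s:physics} translates them into the language of curve counting and gauge theory.

\subsection{Results on the constant term and the volume of convex cores}\label{s:results}

\subsubsection{Skein algebras and the bracelets basis}
Let $\bS=\bS_{g,b}$ be the complement of $b\geq 1$ points in a closed oriented surface $\overline\bS$ of genus $g$. We assume that $d=3g-3+b$ is positive. Let $\Sk_A(\bS)$ be the Kauffman bracket skein algebra over $\Z[A^{\pm}]$, spanned by framed links in $\bS\times(-1,1)$, with the product given by stacking.

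By a \emph{curve} we mean a simple closed curve which is neither contractible nor peripheral. Let $T_n$ be the polynomial such that $T_n(\lambda+\lambda^{-1})=\lambda^n+\lambda^{-n}$. For a multicurve $\alpha=\sum_j n_j\gamma_j$, where the $\gamma_j$ are disjoint non-isotopic curves and $n_j\geq1$, put
\[ \bT(\alpha)=\prod_j T_{n_j}(\gamma_j)\,.\]
Allowing peripheral components as well, one gets the bracelets basis of $\Sk_A(\bS)$. Dylan Thurston conjectured that its structure constants lie in $\Z_{\geq 0}[A^{\pm}]$ \cite{Thu}. Bousseau proved this for $\bS_{0,4}$ and $\bS_{1,1}$ \cite{Bou}, and the general case is now a theorem \cite{MQ,Pos}.

We set every peripheral loop equal to $2$, which amounts to treating the punctures as cusps. The $\bT(\alpha)$ form a basis of the resulting quotient. We write $\langle x\rangle$ for the coefficient of $\bT(\emptyset)=1$ in $x$, and call it the \emph{constant term}. We study the structure constants
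\[ \langle \bT(\alpha)\bT(\beta)\rangle\in\Z_{\geq0}[A^{\pm}]\,.\]
They vanish unless $\alpha$ and $\beta$ have the same class in $H_1(\overline\bS,\Z/2\Z)$. When the classes agree, we call the pair $(\alpha,\beta)$ \emph{even}.

\subsubsection{The volume of the convex core}
Let $\cT$ be the Teichm\"uller space of complete finite area hyperbolic metrics on $\bS$, and $\ML$ the space of compactly supported measured laminations. We view $\cT$ as the Fuchsian locus in the space of quasi-Fuchsian structures on $\bS\times\R$ with cusps at the punctures. The convex core $C(Y)$ of a quasi-Fuchsian manifold $Y\notin\cT$ has finite volume, and its two boundary components are bent along measured laminations $\mu_Y$ and $\nu_Y$.

\begin{thm}\label{t:volume}
There is a neighborhood $\mathcal U$ of $\cT$ in quasi-Fuchsian space with the following property. Let $Y\in\mathcal U\setminus\cT$, and let $(\alpha_r,\beta_r)$ be any even pairs of multicurves such that
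\[ \frac{2\pi}{r}\,\alpha_r\longrightarrow\mu_Y\quad\text{and}\quad\frac{2\pi}{r}\,\beta_r\longrightarrow\nu_Y \]
in $\ML$ as $r\to\infty$. Then
\begin{equation}
\lim_{r\to\infty}\frac{2\pi}{r}\log\Big|\langle\bT(\alpha_r)\bT(\beta_r)\rangle_{A=e^{i\pi/r}}\Big|=\Vol C(Y)\,.
\end{equation}
\end{thm}

If the bending laminations are rational, one can take fixed curves with growing Chebyshev colours. At the other extreme, if $\alpha_r$ and $\beta_r$ are connected, there are no colours at all: the volume is read off from the Kauffman bracket of the two-component link formed by $\alpha_r$ above $\beta_r$.

Theorem \ref{t:volume} belongs to the family of statements originating in the volume conjecture \cite{Kas,MM,CY}. The closest earlier works that we know are the following.
\begin{enumerate}
\item Costantino, Gu\'eritaud and van der Veen \cite{CGV} study a volume conjecture for hyperbolic polyhedra, in which colours encode dihedral angles.
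\item Wong and Yang \cite{WY} and Yang \cite{Yan} prove volume conjectures for families of cone manifolds with small cone angles. The double of $C(Y)$, for rational bending, is a cone manifold in the opposite regime, with cone angles close to $2\pi$.
\item Bonahon, Wong and Yang \cite{BWY} conjecture that intertwiners of representations of $\Sk_A(\bS)$ detect the volume of mapping tori.
\end{enumerate}
In these works the graph, link or mapping class is fixed. In Theorem \ref{t:volume} the link may change with $r$, and the manifolds obtained form an open set of a deformation space.

The theorem has two limitations. We do not know how far from $\cT$ it remains true, and we do not treat closed surfaces, because the proof uses an ideal triangulation.

\subsubsection{A stronger result for complex $A$}
For $\mu\in\ML$, let $\ell_\mu$ be its length function and $E_{t\mu}$ its earthquake flow. Both extend holomorphically near $\cT$, the flow being defined for small complex $t$. A pair $(\mu,\nu)$ \emph{fills} if every non-zero measured lamination intersects $\mu$ or $\nu$. In this case $\ell_\mu+\ell_\nu$ has a unique minimum $u_*\in\cT$ \cite{Ker2}. We will see that for small $t\neq0$ the map $E_{t\nu}E_{t\mu}$ has a unique fixed point $u(t)$ near $u_*$, and that $u(t)$ is holomorphic in $t$, with $u(0)=u_*$.

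\begin{thm}\label{t:complex}
Let $\cK$ be a compact set of filling pairs. There is $\tau>0$ with the following property. Let $(\alpha_N,\beta_N)$ be even pairs of multicurves, indexed by real numbers $N\to\infty$, such that $(\alpha_N/N,\beta_N/N)\to(\mu,\nu)\in\cK$. Put
\[ Z_N(t)=\langle\bT(\alpha_N)\bT(\beta_N)\rangle_{A=e^{t/4N}}\,.\]
Then for large $N$ the function $Z_N$ has no zero in the complex disc $|t|<\tau$, and $\frac1N\log Z_N$ converges uniformly on this disc to
\begin{equation}\label{e:F}
F(t)=\frac1{2t}\int_0^t(\ell_\mu+\ell_\nu)(u(s))\,ds\,.
\end{equation}
\end{thm}

Theorem \ref{t:volume} is the case of imaginary $t$. There $|Z_N(t)|$ is exponentially smaller than $Z_N(0)$, which is the sum of the absolute values of its terms. The main difficulty is to control this cancellation.

\subsubsection{The distribution of the powers of $A$}
By positivity, the coefficients of $\langle\bT(\alpha_N)\bT(\beta_N)\rangle$, divided by their sum, form a probability distribution on the exponents of $A$.

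\begin{cor}\label{c:gauss}
Under the hypotheses of Theorem \ref{t:complex}, this distribution is asymptotically Gaussian. Its variance is asymptotic to
\[ \frac23\,N^3\,\frac{d^2}{ds^2}\Big|_{s=0}\ell_\mu(E_{s\nu}u_*)>0\,.\]
\end{cor}

\subsection{Structure of the proof: zeros, positivity and a saddle point}\label{s:outline}

The quantum trace of Bonahon and Wong \cite{BW} turns $\bT(\alpha_N)\bT(\beta_N)$ into a function $f_N(t,u)$ of $t$ and of complex shear coordinates $u$. The number $Z_N(t)$ is the average of $f_N(t,\cdot)$ over a compact torus. There are then three steps.

First, we show that $f_N$ has no zeros in a region independent of $N$. By the work of Cho, Kim, Kim and Oh \cite{CKKO}, $f_N$ is the partition function of $O(N)$ spins, and $t$ introduces a coupling of size $O(t/N)$ between any two of them. We prove that such couplings can only shrink a zero-free polydisc by a bounded factor (Lemma \ref{l:spin}). Hence the functions $\frac1N\log f_N$ form a normal family.

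Second, we identify the limit with a generating function of $E_{t\nu}E_{t\mu}$. For Chebyshev polynomials of fixed curves, this follows from a Hamilton--Jacobi equation. Strong positivity gives a Lipschitz estimate in the multicurves at real $(t,u)$. By normality, this is enough to pass to arbitrary multicurves at complex $(t,u)$.

Third, we evaluate the average over the torus by the saddle point method. The saddle is the fixed point $u(t)$. For $t=2i\theta$, it is the quasi-Fuchsian manifold with bending laminations $\theta\mu$ and $\theta\nu$, a family studied by Bonahon \cite{Bon2} and Series \cite{Ser}. Equation \eqref{e:F} then becomes Bonahon's Schl\"afli formula \cite{Bon1}.

\subsection{Curve counts and framed BPS states}\label{s:physics}

This section is not used in the proofs. For $\bS_{0,4}$, Bousseau \cite{Bou} computes the structure constants from the higher genus log Gromov--Witten invariants of a cubic surface, with $A=e^{i\hbar/4}$. Theorem \ref{t:volume} describes these series when the degree tends to infinity while its product with $\hbar$ stays fixed and small. In the language of Gaiotto, Moore and Neitzke \cite{GMN}, the constant term is the spin character of the gauge-neutral framed BPS states of a product of two line operators. Corollary \ref{c:gauss} gives the distribution of their angular momentum at large charge.

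\subsection{Plan of the paper}
Section \ref{s:traces} reviews quantum traces and derives two consequences of positivity. The zero-free region is obtained in Section \ref{s:zeros}, and the limit is computed in Section \ref{s:limit}. We prove Theorem \ref{t:complex} in Section \ref{s:saddle}. Theorem \ref{t:volume} and Corollary \ref{c:gauss} are deduced in Section \ref{s:volume}.

\section{Quantum traces and positivity}\label{s:traces}

In Section \ref{s:shear} we fix coordinates. In Sections \ref{s:state} and \ref{s:quakes} we state the known results on quantum traces and earthquakes that we need. Section \ref{s:pos} contains the two lemmas which rely on positivity.

\subsection{Shear coordinates}\label{s:shear}

Fix an ideal triangulation of $\bS$ without self-folded triangles, with set of edges $\mathcal E$. We identify a multicurve or a measured lamination $\mu$ with its vector $(\mu_e)\in\R^{\mathcal E}$ of intersection numbers with the edges. For $m\in\R^{\mathcal E}$ we write $|m|=\sum_e|m_e|$.

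Let $\Lambda\subset\Z^{\mathcal E}$ be the lattice of vectors whose sum around each triangle is even. Let $p_v\in\Lambda$ be the peripheral loop around the puncture $v$, and put $M=\Lambda/\sum_v\Z p_v$. The group $M$ is torsion-free. Indeed, if $\sum c_vp_v\in\Lambda$ and $v,v',v''$ are the vertices of a triangle, then $c_{v'}+c_{v''}$ and $c_v+c_{v'}+c_{v''}$ are integers, so $c_v$ is an integer.

A vector $m\in\Lambda$ is a disjoint union of curves and peripheral loops exactly when its corner numbers $\frac12(m_e+m_{e'}-m_{e''})$ are nonnegative. Adding $p_v$ raises each corner number at $v$ by one. Hence the class of $m$ in $M$ contains a unique multicurve $\kappa$ without peripheral components, and $|\kappa|\leq C|m|$.

Taking for $u_e$ half of the shear along $e$, we identify
\[ \cT=\{u\in\R^{\mathcal E}\ |\ u\cdot p_v=0\text{ for all }v\}=\operatorname{Hom}(M,\R)\,.\]
This is a vector space of dimension $2d$. We use the norm $\|u\|=\max_e|u_e|$ on $\cT\otimes\C$. Near each real point, $u$ is a holomorphic coordinate on quasi-Fuchsian space.

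Let $\gamma$ be a curve, crossing the edges $e_1,\dots,e_l$ in cyclic order, where $l=|\gamma|$. Let $L_i$ be $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, according to the direction in which $\gamma$ turns after the $i$-th crossing. For $w\in\C^l$, put
\begin{equation}\label{e:P}
P_\gamma(w)=\prod_{i=1}^l\begin{pmatrix}e^{w_i}&0\\0&e^{-w_i}\end{pmatrix}L_i\in SL_2(\C)\,.
\end{equation}
We write $P_\gamma(u)$ when $w_i=u_{e_i}$. For $u\in\cT$, this is the holonomy of $\gamma$, and its trace is $2\cosh(\ell_\gamma(u)/2)$.

Expanding the product gives $\tr P_\gamma(w)=\sum_se^{w\cdot s}$. The sum is over the \emph{admissible states} $s\in\{\pm1\}^l$: each turn imposes either $s_i\geq s_{i+1}$ or $s_i\leq s_{i+1}$. The two constant states are admissible. We put $m(s)=\sum_is_ie_i\in\gamma+2\Z^{\mathcal E}$.

Every curve turns in both directions. Moreover, a simple closed curve which makes a full circuit of the corners at a puncture is peripheral. So there is $l_0$, depending only on the triangulation, such that any $l_0$ consecutive turns of any curve include both directions. A subproduct of \eqref{e:P} containing both kinds of turns has positive entries when $w$ is real.

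\subsection{The state sum}\label{s:state}

The Weil--Petersson Poisson structure is given by a skew form $\sigma\colon\Lambda\times\Lambda\to\frac12\Z$, whose kernel is spanned by the $p_v$. The corresponding quantum torus has the $\Z[A^{\pm1/2}]$-basis $\{z^m\}_{m\in\Lambda}$, with
\[ z^mz^{m'}=A^{\sigma(m,m')}z^{m+m'}\,.\]
We normalize $\sigma$ so that this is the balanced Chekhov--Fock algebra of \cite{BW}.

\begin{thm}[\cite{BW,CKKO}]\label{t:trace}
There is an algebra morphism $\Tr$ from $\Sk_A(\bS)$ to the quantum torus such that $\Tr p_v=z^{p_v}+z^{-p_v}$ and, for every curve $\gamma$,
\begin{equation}\label{e:state}
\Tr\gamma=\sum_{s\ \mathrm{admissible}}A^{Q_\gamma(s)}z^{m(s)}\,.
\end{equation}
Here $Q_\gamma$ is a real quadratic form whose coefficients are bounded independently of $\gamma$.
\end{thm}

We recall how this form of the result arises. The edges cut $\gamma$ into segments. By \cite[Theorem 1.2]{CKKO}, one can order the segments in each triangle by height, so that the two orders induced on each edge agree. The state sum of \cite{BW} then has no correction terms at the edges. The term of an admissible state is an ordered product of Weyl monomials, one for each segment, whose exponents are the signs at the two ends of the segment. Rewriting this product as a multiple of $z^{m(s)}$ produces one bounded bilinear term for each pair of segments in a common triangle. Each crossing belongs to two segments, so the coefficients of $Q_\gamma$ are bounded.

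From now on we set $z^{p_v}=1$, so that exponents lie in $M$. We write $\vartheta_\alpha$ for the image of $\Tr\bT(\alpha)$. Given $N$, the \emph{symbol} of $x=\sum_mc_m(A)z^m$ is the entire function
\[ x(t,u)=\sum_m c_m(e^{t/4N})\,e^{u\cdot m}\,.\]
Define the isomorphism $J\colon M\otimes\R\to\cT$ by $(Jm)\cdot m'=\sigma(m,m')$. Then
\begin{equation}\label{e:shift}
(xz^m)(t,u)=e^{u\cdot m}\,x\Big(t,u-\frac t{4N}Jm\Big)\,.
\end{equation}

\subsection{Lengths and earthquakes}\label{s:quakes}

Put $H_\mu=\frac12\ell_\mu$, and regard $dH_\mu$ as an element of $M\otimes\R$. We use the following classical facts.
\begin{enumerate}
\item The function $H_\mu(u)$ is continuous in $(\mu,u)$, and $H_\mu\geq c|\mu|$ on compact subsets of $\cT$. Weighted curves are dense in $\ML$. See \cite{Ker1}.
\item The earthquake flow $E_{t\mu}$ is the flow of the vector field
\begin{equation}\label{e:field}
\mathsf v_\mu=\tfrac12\,J\,dH_\mu\,.
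\end{equation}
\item For $(\mu,\nu)\neq(0,0)$, the function $H_\mu+H_\nu$ has a critical point if and only if $(\mu,\nu)$ fills. This point is then its unique minimum \cite{Ker2}.
\end{enumerate}

The constant in \eqref{e:field} matters, so we recall where it comes from. Expanding the commutator of two curves to first order in $\log A$ gives the Goldman bracket \cite{Gol,Tur}. In terms of lengths, it reads
\[ \sigma(d\ell_\gamma,d\ell_{\gamma'})=4\sum_{p\in\gamma\cap\gamma'}\cos\phi_p\,,\]
where $\phi_p$ is the angle at $p$. Thus $\mathsf v_\gamma\ell_{\gamma'}=\sum_p\cos\phi_p$, which characterizes the unit speed twist \cite{Wol}. The case of laminations follows by continuity \cite{Ker1}. Orientation conventions decide whether this is the left or the right earthquake. By Lemma \ref{l:even} below, the function \eqref{e:F} is the same for both.

\subsection{Two consequences of positivity}\label{s:pos}

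We write $x\geq y$ if all coefficients of $x-y$ lie in $\Z_{\geq0}[A^{\pm1/2}]$. The following inequality is known \cite{CKKO}:
\begin{equation}\label{e:laurent}
\vartheta_{n\gamma}\geq z^{n\gamma}+z^{-n\gamma}\quad\text{for every curve $\gamma$ and every $n\geq1$}\,.
\end{equation}
To check it, put $\lambda=z^\gamma$ and write $\vartheta_\gamma=\lambda+\lambda^{-1}+R$, with $R\geq0$ by \eqref{e:state}. The elements $D_n=T_n(\vartheta_\gamma)-\lambda^n-\lambda^{-n}$ satisfy $D_0=0$, $D_1=R$ and
\[ D_{n+1}-\lambda D_n=\lambda^{-1}(D_n-\lambda D_{n-1})+R\,T_n(\vartheta_\gamma)\,.\]
By induction, $D_n\geq\lambda D_{n-1}\geq0$. In particular, $\vartheta_\alpha\geq0$ for every multicurve $\alpha$.

\begin{lem}\label{l:constant}
For $x\in\Sk_A(\bS)$, the constant term $\langle x\rangle$ is the coefficient of $z^0$ in $\Tr x$.
\end{lem}

\begin{proof}
We must show that $z^0$ does not occur in $\vartheta_\alpha$ when $\alpha=\sum n_j\gamma_j$ is non-empty. As $\vartheta_\alpha\geq0$, we may set $A=1$. By \eqref{e:laurent},
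\[ \vartheta_\alpha=\prod_j(z^{n_j\gamma_j}+z^{-n_j\gamma_j})+R\,,\qquad R\geq0\,.\]
Take a sequence in $\cT$ along which all the lengths $\ell_{\gamma_j}$ tend to $0$. Each $\vartheta_{n_j\gamma_j}$ tends to $2$, whereas $z^{n_j\gamma_j}+z^{-n_j\gamma_j}\geq2$ on $\cT$. So $R$ tends to $0$, and therefore $z^0$ does not occur in $R$.

If $z^0$ occurred in the product, we would have a relation $\sum\pm n_j\gamma_j=\sum k_vp_v$. Moving the negative terms to the other side would give two non-isotopic systems of disjoint loops with the same intersection numbers with the edges. This is impossible.
\end{proof}

\begin{thm}[Strong positivity \cite{Bou,MQ,Pos}]\label{t:pos}
The structure constants of the bracelets basis of $\Sk_A(\bS)$ belong to $\Z_{\geq0}[A^{\pm}]$.
\end{thm}

\begin{lem}\label{l:lipschitz}
Fix $C_0>0$. There is $C>0$ such that, for multicurves with $|\alpha|,|\alpha'|,|\beta|,|\beta'|\leq C_0N$ and for real $(t,u)$ with $|t|,\|u\|\leq C_0$,
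\[ \big|\log(\vartheta_{\alpha'}\vartheta_{\beta'})(t,u)-\log(\vartheta_\alpha\vartheta_\beta)(t,u)\big|\leq C\big(|\alpha'-\alpha|+|\beta'-\beta|\big)\,.\]
\end{lem}

\begin{proof}
Let $\kappa$ be the multicurve whose class in $M$ is $\alpha'-\alpha$, so that $|\kappa|\leq C|\alpha'-\alpha|$. By Theorem \ref{t:trace}, before setting $z^{p_v}=1$, the quantum trace of the basis element indexed by $m\in\Lambda$ has highest term $z^m$. The coefficient of this term is $1$ \cite{AK}. So the basis element indexed by $\alpha+\kappa$ occurs in $\bT(\alpha)\bT(\kappa)$ with coefficient $A^{\sigma(\alpha,\kappa)}$. It is the product of $\bT(\alpha')$ and of peripheral factors, which specialize to $T_n(2)=2$. Theorem \ref{t:pos} now gives
\[ \vartheta_{\alpha'}\vartheta_\beta\leq A^{-\sigma(\alpha,\kappa)}\,\vartheta_\alpha\vartheta_\kappa\vartheta_\beta\,.\]

By \eqref{e:state}, $\vartheta_\kappa$ is a sum of at most $2^{|\kappa|}$ terms $A^az^m$, with $|m|\leq|\kappa|$ and $|a|\leq C|\kappa|^2$. The exponents of $z$ in $\vartheta_\alpha$ and $\vartheta_\beta$ are $O(N)$, and $\log A=O(1/N)$. So inserting one term of $\vartheta_\kappa$ multiplies each of the positive terms of $(\vartheta_\alpha\vartheta_\beta)(t,u)$ by at most $e^{C|\kappa|}$. Hence
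\[ (\vartheta_{\alpha'}\vartheta_\beta)(t,u)\leq e^{C|\kappa|}\,(\vartheta_\alpha\vartheta_\beta)(t,u)\,.\]
We conclude by exchanging $\alpha$ and $\alpha'$, and by arguing in the same way for the second factor.
\end{proof}

\section{A zero-free region}\label{s:zeros}

In Section \ref{s:spin} we prove a general lemma on spin systems with complex weights. We apply it to products of curves in Section \ref{s:products}.

\subsection{Weak couplings preserve zero-free polydiscs}\label{s:spin}

The proof of the next lemma applies Nagumo's method for the Cauchy--Kovalevskaya theorem \cite{Nag} to the hierarchy of all correlation functions. A similar use of that theorem is known in kinetic theory \cite{Uka}.

\begin{lem}\label{l:spin}
For every $\rho>0$ there are $\tau,C>0$ such that the following holds for every $n$. Let $p\colon\{-1,0,1\}^n\to\C$ be such that $G(w)=\sum_sp(s)e^{w\cdot s}$ has no zero for $\max_i|w_i|<4\rho$. Let $Q_{ij}$ be complex numbers with $|Q_{ij}|\leq1/n$. Then
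\[ f(t,w)=\sum_sp(s)\exp\Big(w\cdot s+t\sum_{i,j}Q_{ij}s_is_j\Big) \]
has no zero for $|t|<\tau$ and $\max_i|w_i|<\rho$. On this region, $|\log(f(t,w)/G(0))|\leq Cn$.
\end{lem}

\begin{proof}
All constants in this proof depend only on $\rho$. For a multi-index $I$, put $g_I=\partial_w^If/f$. We write $I+i$ for $I$ with its $i$-th entry raised by one.

We first bound $g_I$ at $t=0$. As a function of $e^{w_i}$, the product $e^{w_i}G$ is a polynomial of degree at most $2$ with no zero for $|w_i|<4\rho$. Factoring it gives $|\partial_iG/G|\leq C$ on the polydisc of radius $3\rho$. So changing $k$ of the variables within this polydisc multiplies $|G|$ by at most $C^k$. We apply Cauchy's formula in the variables occurring in $I$, and use $\partial_i^3G=\partial_iG$ to assume that each occurs at most twice. We obtain $B\geq1$ such that
\begin{equation}\label{e:initial}
|g_I(0,w)|\leq B^{|I|}\quad\text{for }\max_i|w_i|<2\rho\,.
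\end{equation}

We have $\partial_jg_I=g_{I+j}-g_Ig_j$ and $\partial_tg_I=\sum Q_{ij}(g_{I+i+j}-g_Ig_{i+j})$. Substituting the first identity into the second gives
\begin{equation}\label{e:hierarchy}
\partial_tg_I=\sum_{i,j}Q_{ij}\big(\partial_jg_{I+i}-g_I\,\partial_jg_i+g_j\,\partial_ig_I\big)\,.
\end{equation}

Put $D(w)=2\rho-\max_i|w_i|$. If $h$ is holomorphic on the polydisc $D>0$ and $|h|\leq D^{-k}$, then
\begin{equation}\label{e:nagumo}
\sum_j|\partial_jh|\leq e\,(k+1)\,D^{-k-1}\,.
\end{equation}
Indeed, the left side is the derivative of $h$ along a vector whose entries have modulus one, and we apply Cauchy's inequality on a disc of radius $D/(k+1)$ in this direction. The constant in \eqref{e:nagumo} does not depend on $n$.

Write $g_I=\sum_kg_I^{(k)}(w)t^k$ and $K=21eB$. We claim that
\[ |g_I^{(k)}|\leq\frac{B^{|I|}K^k}{(k+1)^2D^k}\,.\]
For $k=0$, this is \eqref{e:initial}. Assume it up to $k$. In each of the three terms of \eqref{e:hierarchy}, we sum over the differentiated index using \eqref{e:nagumo}. The sum over the other index is cancelled by the factor $1/n$. This gives
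\[ (k+1)|g_I^{(k+1)}|\leq3e\,(k+1)\frac{B^{|I|+1}K^k}{D^{k+1}}\sum_{a+a'=k}\frac1{(a+1)^2(a'+1)^2}\,.\]
The last sum is at most $7/(k+2)^2$, and the claim follows.

So for $|t|<\rho/K$ and $\max_i|w_i|<\rho$, the series $g_I$ converges and is bounded by $2B^{|I|}$. Thus $\partial_tf/f=\sum Q_{ij}g_{i+j}$ extends holomorphically to this region, and is bounded there by $2B^2n$. As $f$ is entire in $t$, it equals $G(w)$ times the exponential of the integral of this function. Finally, $|\log(G(w)/G(0))|\leq Cn$ by the bound on $\partial_iG/G$.
\end{proof}

\subsection{Products of curves}\label{s:products}

\begin{lem}\label{l:lox}
Let $u_0$ range over a compact subset of $\cT$. There is $\rho>0$ such that, for every curve $\gamma$, we have $\tr P_\gamma(w)\notin[-2,2]$ whenever $|w_i-(u_0)_{e_i}|<4\rho$ for all $i$.
\end{lem}

\begin{proof}
Cut the product \eqref{e:P} into blocks of length at most $2l_0$, each containing both kinds of turns. At $u_0$, the blocks belong to a compact set of matrices with positive entries. As a M\"obius transformation, such a matrix maps the closed right half-plane, including $\infty$, into the open right half-plane. This is an open condition, so it persists for some $\rho$ independent of $\gamma$. The product of the blocks then maps a closed disc of the Riemann sphere into its interior. It therefore has an attracting fixed point, and its trace is not in $[-2,2]$.
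\end{proof}

The Chebyshev polynomials factor as
\begin{equation}\label{e:factor}
T_n(x)=\prod_{k=1}^n\Big(x-2\cos\frac{(2k-1)\pi}{2n}\Big)\,.
\end{equation}
So $\vartheta_\alpha\vartheta_\beta$ is an ordered product of the form
\begin{equation}\label{e:product}
x=\prod_k(\vartheta_{\gamma_k}-c_k)\,,\qquad c_k\in[-2,2]\,,
\end{equation}
where the $\gamma_k$ are curves. Attach a spin $s_i$ and a variable $w_i$ to each of the $n=\sum_k|\gamma_k|$ crossings. In the $k$-th factor, we regard the term $-c_k$ as an additional state, in which all the spins of $\gamma_k$ are $0$. Theorem \ref{t:trace} then gives
\begin{equation}\label{e:spins}
x(t,u)=\sum_sp(s)\exp\Big(\sum_iu_{e_i}s_i+\frac t{4N}Q(s)\Big)\,,
\end{equation}
where the weights $p(s)$ are defined by
\begin{equation}\label{e:G}
G(w)=\sum_sp(s)e^{w\cdot s}=\prod_k\big(\tr P_{\gamma_k}(w)-c_k\big)\,.
\end{equation}
Each factor of \eqref{e:G} involves only its own variables. The real quadratic form $Q$ is the sum of the $Q_{\gamma_k}$ and of the pairings under $\sigma$ of the exponents of different factors. Its coefficients are bounded independently of the curves.

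\begin{prop}\label{p:zerofree}
Fix $C_0>0$ and let $u_0$ range over a compact subset of $\cT$. There are $\rho,\tau,C>0$ such that, for every $N$ and every product \eqref{e:product} with $\sum_k|\gamma_k|\leq C_0N$, we have $x(t,u)=e^{N\Phi(t,u)}$ on
\[ \Omega=\{(t,u)\ |\ |t|<\tau\,,\ \|u-u_0\|<\rho\}\,.\]
Here $\Phi$ is holomorphic on $\Omega$, real at real points, and bounded by $C$.
\end{prop}

\begin{proof}
By Lemma \ref{l:lox}, the function \eqref{e:G} has no zero on a polydisc of fixed radius around $u_0$. As $n\leq C_0N$, Lemma \ref{l:spin} applies after translating $w$ and rescaling $t$. At $u_0$, the $k$-th factor of \eqref{e:G} lies between a positive constant and $e^{C|\gamma_k|}$, so $\log G(u_0)=O(N)$.
\end{proof}

If $\alpha_N/N\to\mu$, then $\frac1N\log\vartheta_{\alpha_N}(0,u)\to H_\mu(u)$ on $\cT$. In particular $H_\mu$ is convex, since $\vartheta_{\alpha_N}\geq0$. By Proposition \ref{p:zerofree} and Vitali's theorem, $H_\mu$ extends holomorphically to $\|u-u_0\|<\rho$. The extension is bounded by $C|\mu|$ and depends continuously on $\mu$. The flow of \eqref{e:field} then defines $E_{t\mu}$ for small complex $t$.

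\section{Computation of the limit}\label{s:limit}

In this section and the next, we use the notation of Theorem \ref{t:complex}. We put $H=H_\mu+H_\nu$ and take $u_0=u_*$. By convexity, $u_*$ depends continuously on $(\mu,\nu)$, so it stays in a compact set. Proposition \ref{p:zerofree} gives
\[ f_N=(\vartheta_{\alpha_N}\vartheta_{\beta_N})(t,u)=e^{N\Phi_N(t,u)} \]
on $\Omega$. Unless stated otherwise, constants depend only on $\cK$. How large $N$ must be is allowed to depend on the sequence. We write $d$ for the differential in $u$.

\begin{prop}\label{p:limit}
After shrinking $\rho$ and $\tau$, the functions $\Phi_N$ converge uniformly on $\Omega$ to a function $\Phi$. With $x_\pm=u\pm\frac t4J\,d\Phi$, we have
\begin{align}
x_+&=E_{t\nu}E_{t\mu}(x_-)\,,\label{e:graph}\\
\partial_t(t\Phi)&=H_\mu(x_-)+H_\nu(x_+)\,.\label{e:pde}
\end{align}
\end{prop}

The proof occupies the rest of the section. The $\Phi_N$ form a normal family. By the Cauchy estimates, we can shrink $\Omega$, depending only on $\cK$, so that both equations make sense for any subsequential limit. Equation \eqref{e:pde} determines the Taylor coefficients of $\Phi$ in $t$ recursively. It therefore suffices to prove that every subsequential limit satisfies \eqref{e:graph} and \eqref{e:pde}.

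\subsection{Bracelets of fixed curves}\label{s:fixed}

Assume that $\mu=a\gamma$ and $\nu=a'\gamma'$ are weighted curves, and that $\alpha_N=\lfloor aN\rfloor\gamma$ and $\beta_N=\lfloor a'N\rfloor\gamma'$. The argument applies to any real center $u_0$. By analytic continuation, we may work on a neighborhood of $(0,u_0)$ depending on $\gamma$ and $\gamma'$, and so may the constants in this subsection.

The factors of \eqref{e:factor} commute. We list them according to the residue of $k$ modulo $\lfloor\sqrt n\rfloor$. Then, in any run of $\epsilon n$ consecutive factors, the roots are asymptotically distributed as $2\cos\pi y$, with $y$ uniform in $[0,1]$.

Let $e^{N\Phi^{(k)}}$ be the symbol of the product of the first $k$ factors of $\vartheta_{\alpha_N}\vartheta_{\beta_N}$. By Proposition \ref{p:zerofree}, the $\Phi^{(k)}$ and their derivatives are uniformly bounded. Suppose that the next factor is $\vartheta_\gamma-c$. By \eqref{e:shift} and Taylor's formula,
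\[ e^{N(\Phi^{(k+1)}-\Phi^{(k)})}=\tr P_\gamma\Big(u+\frac t4J\,d\Phi^{(k)}\Big)-c+O(1/N)\,.\]
Near $(0,u_0)$, the right side stays in a compact subset of the open right half-plane. So $\Phi^{(k+1)}-\Phi^{(k)}=O(1/N)$. The same holds for $\gamma'$.

Rescale $k$ to a time $s\in[0,2]$, so that the factors of $\vartheta_{\alpha_N}$ occupy $[0,1]$ and those of $\vartheta_{\beta_N}$ occupy $[1,2]$. By the Arzel\`a--Ascoli theorem, the $\Phi^{(k)}$ converge along a further subsequence to a function $\Psi(s,t,u)$. We have
\begin{equation}\label{e:potential}
\int_0^1\log(\lambda+\lambda^{-1}-2\cos\pi y)\,dy=\log\lambda\quad\text{for }|\lambda|>1\,.
\end{equation}
By the equidistribution of the roots, it follows that
\begin{equation}\label{e:HJ}
\partial_s\Psi=h_s\Big(u+\frac t4J\,d\Psi\Big)\,,\qquad\Psi|_{s=0}=0\,,\qquad\Psi|_{s=2}=\Phi\,,
\end{equation}
where $h_s=H_\mu$ for $s<1$ and $h_s=H_\nu$ for $s>1$.

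We now use the characteristics of \eqref{e:HJ}. Given $(t,u)$ near $(0,u_0)$, let $q(s)$ be the solution of
\[ \dot q=\frac t4J\,dh_s(x_+(s))\,,\qquad q(2)=u\,,\]
where $x_\pm(s)=q(s)\pm\frac t4Jy(s)$ and $y(s)=d\Psi(s,t,q(s))$. Differentiating \eqref{e:HJ} in $u$, and using that $\sigma$ is skew, gives $\dot y=dh_s(x_+)$. Therefore
\[ \dot x_-=0\,,\qquad\dot x_+=\frac t2J\,dh_s(x_+)\,,\qquad x_+(0)=x_-(0)\,.\]
By \eqref{e:field}, this proves \eqref{e:graph}.

Next, put $W=\partial_t(t\Psi)$. Multiplying \eqref{e:HJ} by $t$ and differentiating in $t$ gives $\partial_sW=h_s(x_+)-dW\cdot\dot q$ along $q$. So
\[ W(2,t,u)=\int_0^2h_s(x_+(s))\,ds\,.\]
Each Hamiltonian is constant along its own flow, so the integral equals $H_\mu(x_-)+H_\nu(x_+(2))$. This proves \eqref{e:pde}.

\subsection{Arbitrary multicurves}

Let $\Phi$ be a subsequential limit of the $\Phi_N$ in the general case. Choose pairs of weighted curves $(\mu_j,\nu_j)$ converging to $(\mu,\nu)$. Let $\Phi^j$ be the limits found for them in Section \ref{s:fixed}. By Proposition \ref{p:zerofree}, the $\Phi^j$ are defined and uniformly bounded on the same domain $\Omega$. By Lemma \ref{l:lipschitz},
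\[ |\Phi^j-\Phi|\leq C\big(|\mu_j-\mu|+|\nu_j-\nu|\big) \]
at the real points of $\Omega$. By Vitali's theorem, $\Phi^j\to\Phi$ locally uniformly on all of $\Omega$. Also, $H_{\mu_j}\to H_\mu$ and $H_{\nu_j}\to H_\nu$ as holomorphic functions. So \eqref{e:graph} and \eqref{e:pde} pass to the limit. This ends the proof of Proposition \ref{p:limit}.

\section{Extraction of the constant term}\label{s:saddle}

Let $\Gamma$ be the lattice of $\xi\in\cT$ such that $\xi_e\in\pi\Z$ for every edge $e$. As $(\alpha_N,\beta_N)$ is even, the exponents of $\vartheta_{\alpha_N}\vartheta_{\beta_N}$ lie in the image of $2\Z^{\mathcal E}$ in $M$. By Lemma \ref{l:constant},
\begin{equation}\label{e:integral}
Z_N(t)=\int_{\cT/\Gamma}f_N(t,u_*+i\xi)\,d\xi\,,
\end{equation}
where $d\xi$ has total mass one. In Section \ref{s:tail} we bound the integrand away from $\xi=0$. In Section \ref{s:end} we compute the contribution of the saddle point.

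\subsection{Estimates away from the saddle point}\label{s:tail}

\begin{lem}\label{l:decay}
There are $c,C>0$ such that the following holds. Let $\xi\in\cT$, let $e$ be an edge, and put $\delta=\dist(\xi_e,\pi\Z)$. For a curve $\gamma$, put $B_\gamma=\exp(H_\gamma(u_*)-c\delta^2\gamma_e)$. Then $B_\gamma\geq1$, the spectral radius of $P_\gamma(u_*+i\xi)$ is at most $B_\gamma$, and for every $\zeta\in\C^{|\gamma|}$,
\[ \big|\tr P_\gamma(u_*+i\xi+\zeta)-\tr P_\gamma(u_*+i\xi)\big|\leq CB_\gamma\big(e^{2\sum_i|\zeta_i|}-1\big)\,.\]
\end{lem}

\begin{proof}
We have $B_\gamma\geq1$ for small $c$, because $H_\gamma(u_*)/|\gamma|$ is bounded below.

Put $L=l_0+2$. Consider a block of $2L+1$ consecutive factors of \eqref{e:P}, centered at a crossing of $e$. We can choose the signs at the two neighbors of the center so that both signs are allowed at the center. Any $l_0$ consecutive factors have a product with positive entries, so these choices can be joined to any signs at the two ends. Hence each entry of the block contains two terms which differ only at the center.

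At $u_*+i\xi$, the phases of these two terms differ by $2\xi_e$. There are boundedly many terms, all of comparable modulus. So the modulus of each entry is at most $1-c_1\delta^2$ times its value at $u_*$. We take $c_1$ small enough that $1-c_1\delta^2\geq\frac12$.

Assume that $|\gamma|>2L$. Then $\gamma$ contains at least $\gamma_e/(4L+1)$ disjoint blocks of this kind. After a cyclic rotation, write $P_\gamma=\prod_jP_j$, where each $P_j$ is either one of these blocks or a single remaining factor. Put $k_j=1-c_1\delta^2$ in the first case and $k_j=1$ in the second. Let $a_j$ be the sum of the $|\zeta_i|$ over the crossings of $P_j$. Entry by entry,
\begin{align*}
|P_j(u_*+i\xi)|&\leq k_jP_j(u_*)\,,\\
|P_j(u_*+i\xi+\zeta)-P_j(u_*+i\xi)|&\leq(e^{a_j}-1)P_j(u_*)\leq k_j(e^{2a_j}-1)P_j(u_*)\,.
\end{align*}
Multiplying these bounds, and using $\tr P_\gamma(u_*)\leq2e^{H_\gamma(u_*)}$, proves both assertions.

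For the finitely many curves with $|\gamma|\leq2L$, the same argument applied to $P_\gamma^{2L+1}$ bounds the spectral radius. The last inequality is clear for them, since $B_\gamma\geq1$.
\end{proof}

A filling pair crosses every edge, so $(\alpha_N)_e+(\beta_N)_e\geq cN$ for all $e$ and large $N$. Write $\vartheta_{\alpha_N}\vartheta_{\beta_N}$ in the form \eqref{e:product}. With the notation of Lemma \ref{l:decay}, we obtain
\begin{equation}\label{e:B}
\prod_kB_{\gamma_k}\leq\exp N\big(H(u_*)-c\delta^2+o(1)\big)\,.
\end{equation}
At $t=0$, the modulus of each of the at most $2d$ factors $T_n(\gamma)$ is at most $2B_\gamma^n$. Taking $e$ with $|\xi_e|=\|\xi\|$, we deduce that $\re H(u_*+i\xi)\leq H(u_*)-c\|\xi\|^2$ for small $\xi$. In other words,
\begin{equation}\label{e:hess}
\Hess H(u_*)\text{ is positive definite, uniformly over }\cK\,.
\end{equation}

\begin{prop}\label{p:tail}
For every $\delta>0$ there are $c,\tau>0$ such that, for large $N$,
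\[ |f_N(t,u_*+i\xi)|\leq e^{N(H(u_*)-c)} \]
whenever $|t|<\tau$ and $\dist(\xi,\Gamma)\geq\delta$.
\end{prop}

\begin{proof}
By compactness of $\cT/\Gamma$, there is $\delta'>0$ such that each such $\xi$ has an edge $e$ with $\dist(\xi_e,\pi\Z)\geq\delta'$. We apply Lemma \ref{l:decay} to this edge.

We first bound the function $G$ of \eqref{e:G}. Let $\eta\in(0,1)$. For a curve $\gamma$, put $x=\tr P_\gamma(u_*+i\xi)$ and $B=B_\gamma$. By Lemma \ref{l:decay} and Bernoulli's inequality,
\[ |\tr P_\gamma(u_*+i\xi+\zeta)-c_k|\leq\big(|x-c_k|+\eta B\big)\,e^{C_\eta\sum_i|\zeta_i|}\,.\]
We claim that, summing over the roots $c_k$ of $T_n$,
\begin{equation}\label{e:riemann}
\sum_{k=1}^n\log\big(|x-c_k|+\eta B\big)\leq n\big(\log B+\epsilon(\eta)\big)+C_\eta\,,
\end{equation}
where $\epsilon(\eta)\to0$ as $\eta\to0$, uniformly in $\gamma$ and $\xi$.

Indeed, the left side is a Riemann sum of a function with Lipschitz constant $2\pi/\eta$. It differs by at most $C_\eta$ from $n(\log B+I_\eta)$, where
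\[ I_\eta=\int_0^1\log\Big(\Big|\frac xB-\frac2B\cos\pi y\Big|+\eta\Big)\,dy\,.\]
Here $x=\lambda+\lambda^{-1}$ with $1\leq|\lambda|\leq B$. The set of all such pairs $(x/B,1/B)$ becomes compact after adding the pairs $(x',0)$ with $|x'|\leq1$. On this compact set, $I_\eta$ is continuous and decreases to $I_0$, and $I_0\leq0$ by \eqref{e:potential}. Dini's theorem applied to $\max(I_\eta,0)$ proves \eqref{e:riemann}.

There are at most $2d$ Chebyshev polynomials, with $O(N)$ roots in total. Fix $\eta$ small enough. Combining \eqref{e:B} and \eqref{e:riemann}, we get $c>0$ such that, for large $N$ and all complex $\zeta$,
\begin{equation}\label{e:Gbound}
|G(u_*+i\xi+\zeta)|\leq\exp\Big(N(H(u_*)-2c)+C_\eta\sum_i|\zeta_i|\Big)\,.
\end{equation}

We now restore $t$ by a Hubbard--Stratonovich transformation. View $Q$ in \eqref{e:spins} as a real symmetric matrix of size $n=O(N)$. Its entries are bounded, so its operator norm is $O(N)$. By diagonalizing it, we find a complex symmetric square root $S$ of $tQ/2N$, with operator norm at most $C\sqrt{|t|}$. Let $X$ be a standard Gaussian vector in $\R^n$, and put $\zeta=SX$. Then $\mathbb E\,e^{\zeta\cdot s}=e^{tQ(s)/4N}$, and so
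\[ f_N(t,u_*+i\xi)=\mathbb E\,G(u_*+i\xi+\zeta)\,.\]
By the Cauchy--Schwarz inequality, $\sum_i|\zeta_i|\leq C\sqrt{|t|}\,(n+\sum_iX_i^2)$. Hence $\mathbb E\exp(C_\eta\sum_i|\zeta_i|)\leq e^{cN}$ for small $t$. Together with \eqref{e:Gbound}, this proves the proposition.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:complex}}\label{s:end}

The map $(t,u)\mapsto(E_{t\nu}E_{t\mu}u-u)/t$ is holomorphic, and equals $\frac12J\,dH(u)$ at $t=0$. By \eqref{e:hess} and the implicit function theorem, it has for small $t$ a unique zero $u(t)$ in a ball around $u_*$. The radius of the ball and the range of $t$ depend only on $\cK$.

Since $\Phi(0,\cdot)=H$, the function $\Phi(t,\cdot)$ also has a unique critical point near $u_*$. By \eqref{e:graph}, it is a fixed point of $E_{t\nu}E_{t\mu}$, so it is $u(t)$. By \eqref{e:pde},
\[ \frac d{dt}\big(t\,\Phi(t,u(t))\big)=H(u(t))\,.\]
Therefore $\Phi(t,u(t))$ is the function $F(t)$ of \eqref{e:F}.

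For small $t$ and large $N$, let $u_N(t)$ be the critical point of $\Phi_N(t,\cdot)$ near $u_*$, and put $F_N(t)=\Phi_N(t,u_N(t))$. Then $u_N\to u$ and $F_N\to F$ uniformly in $t$. In particular,
\[ \|u_N(t)-u_*\|+|F_N(t)-H(u_*)|\leq C|t|+o(1)\,.\]
Using \eqref{e:hess}, fix $\delta>0$ so small that the ball $\|\xi\|\leq\delta$ embeds in $\cT/\Gamma$, and that $\re\Hess\Phi_N$ is uniformly positive definite on $\|u-u_*\|\leq2\delta$, for small $t$ and large $N$.

By Proposition \ref{p:tail}, the complement of this ball contributes $O(e^{N(H(u_*)-c)})$ to \eqref{e:integral}. By Stokes' theorem, we can translate the remaining chain $\{u_*+i\xi\ |\ \|\xi\|\leq\delta\}$ to $\{u_N(t)+i\xi\ |\ \|\xi\|\leq\delta\}$. On the side swept out by its boundary,
\[ \re\Phi_N\leq H(u_*)-c\delta^2+C|t|+o(1)\,.\]
For small $\tau$, both errors are thus exponentially smaller than $|e^{NF_N(t)}|$.

On the translated chain, $\re(\Phi_N-F_N(t))\leq-c\|\xi\|^2$. Rescaling $\xi$ by $\sqrt N$ and using dominated convergence, we obtain
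\[ Z_N(t)=N^{-d}e^{NF_N(t)}\Big(\int_{\cT}e^{-\frac12\Hess\Phi(t,u(t))(\xi,\xi)}\,d\xi+o(1)\Big)\,,\]
uniformly for $|t|<\tau$. The Gaussian integral is a non-zero constant times $(\det\Hess\Phi)^{-1/2}$, so it is bounded away from $0$ and $\infty$. Hence $Z_N$ has no zero for large $N$, and $\frac1N\log Z_N\to F$. This ends the proof of Theorem \ref{t:complex}.

\section{Comparison with the volume of the convex core}\label{s:volume}

In Section \ref{s:sym} we describe a symmetry of the fixed point and prove Corollary \ref{c:gauss}. In Section \ref{s:bend} we recall three facts on convex cores, and in Section \ref{s:final} we prove Theorem \ref{t:volume}.

\subsection{A symmetry of the fixed point}\label{s:sym}

\begin{lem}\label{l:even}
The points $u^+(t)=E_{t\mu/2}\,u(t)$ and $u^-(t)=E_{-t\nu/2}\,u(t)$ are even functions of $t$. They belong to $\cT$ when $t$ is real or imaginary. Moreover,
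\[ H(u(t))=H_\mu(u^+(t))+H_\nu(u^-(t))\,.\]
\end{lem}

\begin{proof}
The point $E_{t\mu}u(t)=E_{-t\nu}u(t)$ is fixed by $E_{-t\nu}E_{-t\mu}$. By uniqueness, it is $u(-t)$. This gives $u^\pm(-t)=u^\pm(t)$. The functions $u^\pm$ are real for real $t$, so they are real power series in $t^2$. The last identity holds because $H_\mu$ and $H_\nu$ are constant along their own flows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gauss}]
The $k$-th cumulant of the distribution is $(4N)^k(\log Z_N)^{(k)}(0)$. By Theorem \ref{t:complex}, it equals $4^kN^{k+1}(F^{(k)}(0)+o(1))$. After dividing the exponents by $N^{3/2}$, all cumulants of order $k\geq3$ tend to $0$. It remains to compute $F''(0)$.

By Lemma \ref{l:even}, $u(t)=u_*+\frac t2\mathsf v_\nu+O(t^2)$. Hence
\[ (tF)'=H(u(t))=H(u_*)+\frac{t^2}8\Hess H(\mathsf v_\nu,\mathsf v_\nu)+O(t^3)\,,\]
and $16F''(0)=\frac43\Hess H(\mathsf v_\nu,\mathsf v_\nu)$. This is positive by \eqref{e:hess}, because $H_\nu$ has no critical point. As $dH(u_*)=0$ and $\mathsf v_\nu H_\nu=0$, we have $\Hess H(\mathsf v_\nu,\mathsf v_\nu)=\frac12\mathsf v_\nu^2\ell_\mu(u_*)$.
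\end{proof}

\subsection{Bending}\label{s:bend}

For $u\in\cT$, the point $E_{\pm i\theta\mu}u$ is the representation obtained by bending $u$ along $\theta\mu$, in one direction or the other. Indeed, the quakebend of \cite{EM} is holomorphic in its parameter and agrees with the earthquake for real values. We use the following results. The first two are reviewed, for surfaces with cusps, in \cite[Section 2]{Ser}.
\begin{enumerate}
\item A quasi-Fuchsian manifold $Y$ is obtained from the hyperbolic metrics on the two components of $\partial C(Y)$ by bending, in opposite directions, along $\mu_Y$ and $\nu_Y$. These metrics and laminations depend continuously on $Y$, including along $\cT$ \cite{EM,KS}.
\item Conversely, let $(u,\mu)$ range over a compact subset of $\cT\times\ML$. For small $\theta$, bending $u$ along $\theta\mu$ gives a quasi-Fuchsian manifold. One boundary component of its convex core, determined by the direction of bending, has metric $u$ and bending lamination $\theta\mu$ \cite{EM}.
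\item Along a differentiable cusp-preserving family, the volume of the convex core has a right derivative. It is half the length of the derivative of the bending lamination. This includes families starting at a Fuchsian point \cite[Main Theorem]{Bon1}.
\end{enumerate}

\subsection{End of the proof of Theorem \ref{t:volume}}\label{s:final}

It suffices to find a neighborhood of each $u_0\in\cT$ in which the conclusion holds. Let $\cK_0$ be the set of pairs $(\mu,\nu)$ with $|\mu|+|\nu|=1$ and $dH_\mu+dH_\nu=0$ at $u_0$. This is a compact set of filling pairs, by Section \ref{s:quakes}. Filling is an open condition, so $\cK_0$ has a compact neighborhood $\cK$ consisting of filling pairs.

Let $Y\notin\cT$ be close to $u_0$, with coordinate $u$. Write $(\mu_Y,\nu_Y)=\theta(\mu,\nu)$, where $|\mu|+|\nu|=1$. By (1), $\theta$ is small, and there are $y^\pm\in\cT$ close to $u_0$ such that
\begin{equation}\label{e:bend}
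u=E_{-i\theta\mu}\,y^+=E_{i\theta\nu}\,y^-\,.
\end{equation}
Here we have replaced $u$ by its complex conjugate if necessary, which does not change the volume.

Taking imaginary parts in \eqref{e:bend} gives $\mathsf v_\mu(y^+)+\mathsf v_\nu(y^-)=O(\theta)$. So $(\mu,\nu)$ approaches $\cK_0$ as $Y$ approaches $u_0$. For $Y$ close enough, $(\mu,\nu)$ lies in $\cK$, its minimum $u_*$ is close to $u$, and $2\theta<\tau$.

Conjugating \eqref{e:bend} gives $\bar u=E_{2i\theta\mu}u$ and $u=E_{2i\theta\nu}\bar u$. By uniqueness of the fixed point, $u=u(2i\theta)$. For $0\leq\varphi\leq\theta$, Lemma \ref{l:even} gives
\[ u(2i\varphi)=E_{-i\varphi\mu}\,u^+(2i\varphi)=E_{i\varphi\nu}\,u^-(2i\varphi)\,,\]
with $u^\pm(2i\varphi)\in\cT$. By (2), these points form a real analytic path of quasi-Fuchsian manifolds, with boundary metrics $u^\pm(2i\varphi)$ and bending laminations $\varphi\mu$ and $\varphi\nu$. Let $V(\varphi)$ be the volume of the convex core. We have $V(0)=0$. Applying (3) in both directions along the path gives
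\[ V'(\varphi)=\tfrac12\ell_\mu(u^+(2i\varphi))+\tfrac12\ell_\nu(u^-(2i\varphi))=H(u(2i\varphi))\,.\]
Comparing with \eqref{e:F}, we obtain
\[ \Vol C(Y)=V(\theta)=\theta\,F(2i\theta)\,.\]

Finally, put $N=\theta r/2\pi$ and $t=2i\theta$. Then $(\alpha_r/N,\beta_r/N)\to(\mu,\nu)$ and $e^{t/4N}=e^{i\pi/r}$. By Theorem \ref{t:complex},
\[ \frac{2\pi}r\log\Big|\langle\bT(\alpha_r)\bT(\beta_r)\rangle_{A=e^{i\pi/r}}\Big|=\frac\theta N\log|Z_N(2i\theta)|\longrightarrow\theta\,F(2i\theta)=\Vol C(Y)\,.\]
This ends the proof of Theorem \ref{t:volume}.

\end{document}
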